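\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\RP}{\texttt{RP}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Past}{\mathrm{Past}}
\newcommand{\eps}{\varepsilon}

\title{Bridge-Free Path Systems Are Nearly as Sparse as Lattices:\\
Reachability Preservers of Size $n^{6/5+o(1)}$ and\\ Unweighted Distance Preservers Below $n^{4/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bodwin, Hoppenworth, and Trabelsi showed that several problems in network design are governed by $\beta(n,p,\infty)$, the largest size of a bridge-free system of $p$ paths on $n$ nodes. The best lower bounds come from lattice points in convex position. We show that these constructions are close to optimal, and we draw consequences for distance preservers.
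\begin{itemize}
\item We determine $\beta(n,p,\infty)$, and hence the worst-case size of a reachability preserver, to within a factor $O(n^{0.036})$ for all $p\le n^2$. At $p=n$ the upper bound drops from about $n^{1.293}$ to $n^{6/5+o(1)}$, against a lower bound of $n^{7/6}$.
\item Any $n$ demand pairs in an unweighted graph, directed or undirected, have a distance preserver on $n^{13/10+o(1)}$ edges. The previous bounds were $O(n^{4/3})$ for undirected graphs and $O(n^{3/2})$ for directed graphs. For $n^{0.83}\le p\le n^{2-\Omega(1)}$, our bound is polynomially smaller than the $O(n^{2/3}p^{2/3}+n)$ conjectured by Bodwin and Vassilevska Williams. The same bounds hold for $(1+\eps)$-approximate preservers in directed graphs with polynomially bounded weights.
\end{itemize}
The proof analyzes random walks on an extremal system, and it uses forbidden bridges of unbounded size.
\end{abstract}

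\section{Introduction}

How many edges of an $n$-node graph must be kept in order to preserve reachability, or distance, between $p$ given pairs of nodes? These are two of the basic extremal questions in network design \cite{CE06,AB18}. Bodwin, Hoppenworth, and Trabelsi \cite{BHT23} showed that the first is equivalent to a girth problem for path systems. They also showed that constructions for this girth problem give lower bounds for path oracles, shortcut sets, and directed flow-cut gaps. This led them to ask how far the known constructions can be improved.

We show that there is little room for improvement. Our upper bound has the same form as the lattice lower bound, and it is polynomially better than earlier upper bounds whenever $n^{1/2+\Omega(1)}\le p\le n^{2-\Omega(1)}$.

\subsection{Preservers and Bridge-Free Path Systems}

\begin{definition}[Preservers \cite{CE06,AB18}]
Let $G$ be a graph with a set of demand pairs. A subgraph $H$ is a \emph{reachability preserver} if every demand pair joined by a path in $G$ is joined by a path in $H$. It is a \emph{distance preserver} if every demand pair has the same distance in $H$ as in $G$. It is a \emph{$(1+\eps)$-approximate preserver} if these distances grow by a factor of at most $1+\eps$.

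We write $\RP(n,p)$ for the worst-case number of edges in a sparsest reachability preserver, over directed graphs with $n$ nodes and at most $p$ demand pairs.
\end{definition}

\begin{definition}[Path Systems and Bridges \cite{BHT23}]
A \emph{path system} $S=(V,\Pi)$ consists of a set of nodes and a collection of \emph{paths}, each a sequence of distinct nodes. Its \emph{size} is $\|S\|=\sum_{\pi\in\Pi}|\pi|$. For $k\ge2$, a \emph{$k$-bridge} consists of distinct nodes $v_1,\dots,v_k$ and distinct paths $\pi_1,\dots,\pi_k$, where $v_i$ precedes $v_{i+1}$ on $\pi_i$ for each $i<k$, and $v_1$ precedes $v_k$ on $\pi_k$.
\end{definition}

We write $\beta(n,p,\infty)$ for the largest size of an acyclic bridge-free system with at most $n$ nodes and at most $p$ paths. It is shown in \cite{BHT23} that requiring acyclicity changes this quantity only by a constant factor, and that $\RP(n,p)=\Theta(\beta(n,p,\infty))$ for $p\le n^2$.

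The best lower bound is due to Abboud and Bodwin \cite{AB18}, building on Coppersmith and Elkin \cite{CE06}. For every fixed integer $k\ge1$,
\begin{equation}\label{eq:lower}
\beta(n,p,\infty)=\Omega\left(n^{2/(k+1)}p^{(k-1)/k}\right).
\end{equation}
For $p\le n^{1/2}$ the answer is $\Theta(n)$. For larger $p$, the known upper bounds come from forbidding bridges of size at most three \cite{AB18} or at most four \cite{BHT23,BL25}. See Table~\ref{tbl:bounds}.

\begin{table}[t]
\centering\small
\begin{tabular}{llll}
\hline
\textbf{Object} & \textbf{Bound} & \textbf{Exponent at $p=n$} & \textbf{Source}\\
\hline
Reachability preservers & $O(n^{2/3}p^{2/3}+n)$ & $1.333\ldots$ & \cite{AB18}\\
 & $O(n^{3/4}p^{1/2}+n^{5/8}p^{11/16}+n)$ & $1.3125$ & \cite{BHT23}\\
 & $O(n^{3/4}p^{1/2}+n^{2-\sqrt2+o(1)}p^{1/\sqrt2}+n)$ & $1.292\ldots$ & \cite{BL25}\\
 & Theorem~\ref{thm:main} & $\mathbf{1.2}$ & \textbf{New}\\
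 & lower bound \eqref{eq:lower} & $1.166\ldots$ & \cite{AB18}\\
\hline
Distance preservers, & $O(n^{5/6}p^{2/3}+n)$, directed & $1.5$ & \cite{HXX25}\\
unweighted & $O(n^{2/3}p^{2/3}+np^{1/3})$, undirected & $1.333\ldots$ & \cite{BVW21}\\
 & $O(n^{8/9}p^{4/9})$, undirected, $n^{1/2}\le p\le n$ & $1.333\ldots$ & \cite{CCTY26}\\
 & Theorem~\ref{thm:dist}, directed or undirected & $\mathbf{1.3}$ & \textbf{New}\\
 & $\Omega(n^{4/5}p^{2/5})$, $n^{1/2}\le p\le n$ & $1.2$ & \cite{CE06}\\
\hline
$(1+\eps)$-approximate, & $\widetilde O(n^{2/3}p^{2/3}+np^{1/3})$ & $1.333\ldots$ & \cite{KP22,BW23}\\
directed weighted & Theorem~\ref{thm:dist} & $\mathbf{1.3}$ & \textbf{New}\\
\hline
\end{tabular}
\caption{Size bounds for $p$ demand pairs in $n$-node graphs.}\label{tbl:bounds}
\end{table}

\subsection{New Extremal Bounds}

\begin{theorem}\label{thm:main}
Let $p=n^{r+o(1)}$ with $1/2\le r\le2$. Then $\beta(n,p,\infty)$ and $\RP(n,p)$ are at most $n^{E_1(r)+o(1)}$, where
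\[
E_1(r)=\frac{4+4r-2\sqrt{3r-r^2-1}}{5}.
\]
In particular, both are at most $n^{o(1)}\left(n^{4/5}p^{2/5}+n^{2/5}p^{4/5}\right)$ in this range.
\end{theorem}

The last sentence holds because $E_1$ is strictly convex, with values $1,\ 6/5,\ 2$ at $r=1/2,\ 1,\ 2$.

Convexity also shows that the gap between $E_1$ and the exponent in \eqref{eq:lower} is largest at one of the breakpoints $r=2k/(k+2)$ of the lower bound. The maximum is $0.0351\ldots$, at $r=2/3$. For $r=2-t$ with $t$ small, the two exponents are $r+t^2/4+O(t^3)$ and $r+t^2/8+O(t^3)$, whereas earlier upper bounds were $r+\Omega(t)$.

We note three consequences.
\begin{itemize}
\item Path oracles need $O(\RP(n,p)\log n)$ bits \cite{BHT23}, so they obey the same bound.
\item For $1/2<r<1$ we have $E_1(r)<4/5+2r/5$. By the lower bound of \cite{CE06}, reachability in directed graphs is then polynomially cheaper to preserve than distance in \emph{undirected unweighted} graphs.
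\item The reductions of \cite{BHT23} from $\beta(n,n,\infty)$ cannot give a flow-cut gap above $N^{1/6+o(1)}$ on $N$ nodes. Nor can they give a diameter lower bound above $n^{1/5+o(1)}$ for linear-size shortcut sets. In particular, they cannot recover the $\widetilde\Omega(n^{1/4})$ bound of Bodwin and Hoppenworth \cite{BH23}.
\end{itemize}

Theorem~\ref{thm:main} also leads to new upper bounds for distance preservers.

\begin{theorem}\label{thm:dist}
Let $p=n^{r+o(1)}$ with $0\le r\le2$, and let
\[
E_2(r)=\frac{14+5r-2\sqrt{4+10r-5r^2}}{10}.
\]
Any $p$ demand pairs in an $n$-node graph, directed or undirected, have
\begin{enumerate}
\item a distance preserver on $n^{E_2(r)+o(1)}$ edges, if the graph is unweighted;
\item a $(1+\eps)$-approximate preserver on $n^{E_2(r)+o(1)}\log(2W)$ edges, if the weights lie in $[1,W]$ and $\eps>0$ is fixed.
\end{enumerate}
\end{theorem}

By convexity, $n^{E_2(r)}\le n^{o(1)}(np^{3/10}+n^{3/5}p^{7/10})$. For $0.65\le r<2$, part (1) improves polynomially on the upper bounds in Table~\ref{tbl:bounds} and on the bound $O(n+n^{1/2}p)$ of \cite{CE06}.

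Bodwin and Vassilevska Williams \cite{BVW21} conjectured the bound $O(n^{2/3}p^{2/3}+n)$ for undirected unweighted graphs, and Chen, Chen, Tan, and Yang \cite{CCTY26} recently made progress toward it. Theorem~\ref{thm:dist} is polynomially stronger than the conjectured bound for $34/41<r<2$.

\subsection{Technical Overview}

Consider a bridge-free system with $n=x^f$ nodes, path lengths $\ell=x^a$, and node degrees $d=x^b$. Forbidding $2$- and $3$-bridges gives $f\ge2a+b$. We prove
\begin{equation}\label{eq:goal}
f\ge 2a+b+2\sqrt{ab}.
\end{equation}
For comparison, the construction behind \eqref{eq:lower} has $f=2a+b+(k-1)a+2b/(k-1)$. This equals $2a+b+2\sqrt{2ab}$ when $b/a=(k-1)^2/2$.

Take a worst counterexample to \eqref{eq:goal}. Its subsystems cannot be too small. Dividing the path length by $K$ saves at most a factor $K^\alpha$ in nodes, and dividing the degree by $K$ saves at most a factor $K^\gamma$. Here $\alpha>2$ and $\gamma>1$ satisfy $(\alpha-2)(\gamma-1)<1$. We reach a contradiction in three steps.
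\begin{enumerate}
\item We find a scale $v$, polynomially smaller than $n$, at which many paths have about $v$ \emph{targets}. A target is a node $y$ reachable from a long segment of the path, with at most $v$ nodes lying on routes from the segment to $y$.
\item Suppose that random walks with steps of length $\ell/K$, started along such a segment, usually stay among the nodes that can reach $y$. Extremality forces these walks to spread over about $n/K^{\alpha-1}$ nodes, and all of those lie on routes from the segment to $y$. This is impossible when $n/K^{\alpha-1}$ is polynomially larger than $v$. So the segments run along the boundary of the set of nodes that can reach $y$. That boundary has only about $n/K$ nodes.
\item The segments with a common target therefore form a subsystem of degree about $dvK/n$. In it, each node reaches at most $v$ nodes, so we can cut out a piece with about $v$ nodes. With $v$ close to $n/K^{\alpha-1}$, this divides the degree by $K^{\alpha-2}$ and the node count by $K^{\alpha-1}$. That saving is more than $\gamma$ allows.
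\end{enumerate}

Several of these ideas have precedents. Step 1 imitates the Macbeath regions of convex geometry (see \cite{BL88}), with reachability intervals in place of intersections of convex bodies. The analysis of the walks uses the entropy-increment argument of Kaimanovich and Vershik \cite{KV83}; see also \cite{BDKY15}. The observation that the ancestors of a node meet each path in a prefix is familiar from work on shortcut sets \cite{Fin18}.

\subsection{Open Problems}

Our bounds are not tight. The main remaining question is whether the constant $2$ in front of $\sqrt{ab}$ in \eqref{eq:goal} can be raised to $2\sqrt2$. That would show that \eqref{eq:lower} has the right exponent at infinitely many values of $r$.

The largest $p$ for which $\RP(n,p)=O(n)$ is also still unknown. Finally, our proof uses long bridges, so as written it says nothing about systems of bounded bridge girth.

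\section{Preliminaries on Path Systems}

An \emph{incidence} of $S$ is a pair $(z,\pi)$ with $z\in\pi$, so there are $\|S\|$ incidences. The \emph{length} of a path is its number of nodes. The \emph{degree} of a node is the number of paths containing it. A \emph{subsystem} is obtained by deleting nodes, paths, and incidences.

A \emph{route} is a sequence of nodes in which each move goes forward, by any amount, along a specified path. The system is \emph{acyclic} if no route with at least one move returns to its start. In an acyclic system we write $u\preceq z$ if $u=z$ or there is a route from $u$ to $z$. This is a partial order, and we set
\[
\Past(y)=\{z: z\preceq y\},\qquad [u,y]=\{z:u\preceq z\preceq y\}.
\]
Subsystems of an acyclic bridge-free system are acyclic and bridge-free.

\begin{lemma}\label{lem:interval}
Let $S$ be acyclic and bridge-free, and let $u$ precede $z$ on a path $\pi$. Then every route from $u$ to $z$ uses $\pi$, and $[u,z]\subseteq\pi$. In particular, two paths share at most one node.
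\end{lemma}
\begin{proof}
If some route from $u$ to $z$ avoids $\pi$, take one with the fewest moves. Its nodes are distinct by acyclicity. Its paths are distinct too: by acyclicity, two moves along the same path, together with everything between them, could be replaced by one move. So the route forms a bridge with $\pi$.

Now suppose $w\in[u,z]\setminus\pi$, and take a route from $u$ to $z$ through $w$. Consider its part from the last node of $\pi$ before $w$ to the first node of $\pi$ after $w$. Each move in this part has an endpoint outside $\pi$, so it does not use $\pi$. This contradicts the first claim.
\end{proof}

\paragraph{Asymptotic conventions.}
We work with sequences of systems indexed by a real parameter $x\to\infty$. Each system has $x^{O(1)}$ nodes and paths, and we suppress the index. We write $A\lesssim B$ for $A\le x^{o(1)}B$, where the $o(1)$ is uniform over nodes and paths. We write $A\approx B$ if $A\lesssim B\lesssim A$. A system is \emph{regular} if its maximum and minimum degrees satisfy $d_{\max}\approx d_{\min}$, and likewise for its path lengths.

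The next lemma is standard; compare the cleaning lemma of \cite{BHT23}.

\begin{lemma}[Cleaning]\label{lem:clean}
A nonempty system of average length $\ell$ and average degree $d$ has a nonempty regular subsystem with all lengths $\gtrsim\ell$ and all degrees $\gtrsim d$.
\end{lemma}
\begin{proof}
By dyadic pigeonholing, there are $D$ and $L$ such that $M\gtrsim\|S\|$ incidences join the set $V'$ of nodes with degree in $[D,2D)$ to the set $\Pi'$ of paths with length in $[L,2L)$. We have $|V'|\le\|S\|/\max(d,D)$ and $|\Pi'|\le\|S\|/\max(\ell,L)$.

Restrict to these $M$ incidences. Repeatedly delete nodes of degree less than $M/(3|V'|)$ and paths of length less than $M/(3|\Pi'|)$. At most $2M/3$ incidences are lost. The remaining degrees are $\gtrsim\max(d,D)$ and less than $2D$. The remaining lengths are $\gtrsim\max(\ell,L)$ and less than $2L$.
\end{proof}

\begin{definition}[Attainable Triples]
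A triple $(a,b,f)$ of positive reals is \emph{attainable} if there is a sequence of acyclic bridge-free systems with all lengths $\approx x^a$, all degrees $\approx x^b$, and $\approx x^f$ nodes.
\end{definition}

Replacing $x$ by a power of itself shows that positive multiples of attainable triples are attainable. A diagonal argument shows that a limit of attainable triples is attainable, provided its entries are positive.

We will need the known bound from $3$-bridges.

\begin{lemma}[\cite{AB18,BHT23}]\label{lem:three}
Every attainable triple has $f\ge2a+b$.
\end{lemma}
\begin{proof}
Let $\ell$ and $d$ be the minimum length and degree, and fix a path $\pi$. At least $\ell(d-1)$ other paths meet $\pi$, each in one node. Their parts strictly after the meeting node are pairwise disjoint, since a common node would give a $2$- or $3$-bridge. The same holds for their parts strictly before the meeting node. So there are at least $\ell(d-1)(\ell-1)/2$ nodes.
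\end{proof}

\section{Upper Bounds for $\beta(n,p,\infty)$}

In this section we prove:

\begin{theorem}\label{thm:triple}
Every attainable triple has $f\ge2a+b+2\sqrt{ab}$.
\end{theorem}

\subsection{Technical Lemma: Trapped Walks Give Small Subsystems}

Let $S$ be a regular system with $n\ge2$ nodes, minimum length $\ell$, and minimum degree $d$. Let $1\le s\le\ell$ be an integer.

A step of the \emph{$s$-walk} from a node $z$ picks a uniformly random path through $z$ and a uniformly random offset in $\{1,\dots,s\}$. It then moves forward along that path by that offset, treating the path as cyclic. The step \emph{wraps} if it passes the end of the path.

A cyclic shift permutes the incidences of a path, so the distribution $\deg(z)/\|S\|$ is stationary. When the walk starts from this distribution, the starting node and path of each step form a uniformly random incidence. Only the last $s$ incidences of a path can cause a wrap, so
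\begin{equation}\label{eq:wrap}
\Pr[\text{a given step wraps}]\le s/\ell.
\end{equation}

We use the following experiment. Pick a uniformly random incidence $(X_0,\Sigma)$. Then run the $s$-walk $X_0,X_1,\dots,X_J$ with fresh randomness, so that the walk is independent of $\Sigma$ given $X_0$. A family of node sets $(A_\sigma)_{\sigma\in\Pi}$ \emph{traps} the walk if $X_0,\dots,X_J\in A_\Sigma$.

\begin{lemma}[Trapping Lemma]\label{lem:trap}
Let $\eta\in(0,1]$ satisfy $\eta\gtrsim1$, and let $J\ge100\eta^{-1}\ln n$. Suppose that a family of sets, each of size at most $v$, traps the $J$-step $s$-walk with probability at least $\eta$. Then for some $N$ with $s\le N\lesssim\ell$, there is a nonempty subsystem with average length $\gtrsim N$, average degree $\gtrsim d$, and $\lesssim vN/\ell$ nodes.
\end{lemma}
\begin{proof}
Generate $(X_0,\Sigma)$ as follows. Pick a uniformly random incidence $(X_{-1},\Sigma)$, and move cyclically along $\Sigma$ by a random offset in $\{1,\dots,s\}$ to reach $X_0$. Then $(X_0,\Sigma)$ is uniform, and $X_{-1},X_0,X_1,\dots$ is a stationary $s$-walk.

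Let $H_j=H(X_j\mid X_0)$ denote conditional entropy, with natural logarithms. Since $H_0=0$ and $H_J\le\ln n$, some $j<J$ has $H_{j+1}-H_j\le\eta/100$. Fix this $j$ and put $Y=X_j$. Let $P(z,y)$ be the $j$-step transition probability, and let
\[
W(\sigma,y)=\sum_{z\in\sigma}P(z,y),\qquad
C(y,i)=\{z: 2^{-i-1}<P(z,y)\le2^{-i}\}.
\]
Let $i^*\ge0$ be the random index with $X_0\in C(Y,i^*)$, and put $I=1+\lfloor\log_2(8n/\eta)\rfloor$. We show that each of four bad events has probability at most $\eta/8$.

\begin{enumerate}
\item \emph{$W(\Sigma,Y)<sP(X_0,Y)/e$.}
Let $\bar P(y)=\Pr[Y=y\mid X_{-1},\Sigma]$. This is the average of $P(z,y)$ over $s$ distinct nodes $z\in\Sigma$, so $W(\Sigma,y)\ge s\bar P(y)$. Put $\rho=P(X_0,Y)/\bar P(Y)$. The bad event implies $\rho>e$.

Given $(X_{-1},\Sigma,X_0)$, the node $Y$ has law $P(X_0,\cdot)$. Hence $\mathbb E[1/\rho]\le1$, and
\[
\mathbb E[\ln\rho]=H(Y\mid X_{-1},\Sigma)-H(Y\mid X_0)\le H_{j+1}-H_j\le\eta/100.
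\]
The quantity $\ln\rho+1/\rho-1$ is always nonnegative, and it is at least $1/e$ when $\rho>e$. Markov's inequality gives $\Pr[\rho>e]\le e\eta/100<\eta/8$.

\item \emph{$Y\in A_\Sigma$ and $W(\Sigma,Y)<\eta\ell/(8v)$.}
We have $\Pr[Y=y\mid\Sigma=\sigma]=W(\sigma,y)/|\sigma|$. So each of the at most $v$ relevant nodes $y$ has conditional probability less than $\eta/(8v)$.

\item \emph{$i^*\ge I$.}
This implies $P(X_0,Y)<\eta/(8n)$, and there are only $n$ choices for $Y$.

\item \emph{$i^*<I$, and the nodes of $\Sigma\cap C(Y,i^*)$ contribute less than an $\eta/(8I)$ fraction of $W(\Sigma,Y)$.}
Given $(\Sigma,Y)$, the node $X_0$ has law $P(\cdot,Y)/W(\Sigma,Y)$ on $\Sigma$. So each of the $I$ indices contributes less than $\eta/(8I)$ to the probability.
\end{enumerate}

Thus, with probability at least $\eta/2$, the walk is trapped and no bad event occurs. In that case
\begin{equation}\label{eq:long}
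|\Sigma\cap C(Y,i^*)|\ \ge\ 2^{i^*}\frac{\eta}{8I}\,W(\Sigma,Y)\ \ge\ \frac{\eta^2}{64I}\max\left(s,\ \frac{2^{i^*}\ell}{v}\right).
\end{equation}
Fix $(y,i)$ such that \eqref{eq:long} has probability at least $\eta/2$ conditioned on $(Y,i^*)=(y,i)$. Put $C=C(y,i)$ and $N=\max(s,2^i\ell/v)$.

Under this conditioning, $(X_0,\Sigma)$ ranges over the incidences $(z,\sigma)$ with $z\in C$. Their probabilities are proportional to $P(z,y)$, so they differ by a factor of at most $2$. Hence at least an $\eta/4$ fraction of these incidences lie on paths that satisfy \eqref{eq:long}.

Keep those paths and restrict them to $C$. The resulting subsystem has all lengths $\gtrsim N$, which also shows that $N\lesssim\ell$. Its average degree is at least $\eta d/4$. Finally, stationarity gives $\sum_z\deg(z)P(z,y)=\deg(y)$. Therefore
\[
|C|\le 2^{i+1}\deg(y)/d\lesssim2^i\le vN/\ell.\qedhere
\]
\end{proof}

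\subsection{Setup: An Extremal Counterexample}

Suppose that Theorem~\ref{thm:triple} is false. Then for some $\eps\in(0,1)$, the scale-invariant ratio
\[
\frac{f-2a-b+\eps(a+b)}{2\sqrt{ab}}
\]
is less than $1$ at some attainable triple. Normalize to $a+b=1$. By Lemma~\ref{lem:three}, an attainable triple with ratio at most $1$ has $2\sqrt{ab}\ge\eps$ and $1\le f\le3$. These triples therefore form a compact set, and the ratio attains a minimum $c\in(0,1)$.

From now on, $(a,b,f)$ is a minimizer and $S$ is a sequence of systems that attains it. We write $n$, $p$, $\ell$, $d$ for the number of nodes, number of paths, minimum length, and minimum degree of $S$. Thus $\|S\|\approx nd\approx p\ell$. Since we seek a contradiction, we may pass to subsequences freely.

\begin{lemma}[Subsystems Are Large]\label{lem:large}
There are constants $\alpha>2$, $\gamma>1$, and $0<\delta<\min(a,b)$, with
\begin{equation}\label{eq:slopes}
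(\alpha-2)(\gamma-1)<1,
\end{equation}
such that the following hold for each fixed $\xi\in[0,\delta]$.
\begin{enumerate}
\item A subsystem of $S$ with average length $\gtrsim\ell x^{-\xi}$ and average degree $\gtrsim d$ has $\gtrsim nx^{-\alpha\xi}$ nodes.
\item A subsystem of $S$ with average length $\gtrsim\ell$ and average degree $\gtrsim dx^{-\xi}$ has $\gtrsim nx^{-\gamma\xi}$ nodes.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi(a',b')=(2-\eps)a'+(1-\eps)b'+2c\sqrt{a'b'}$, which is increasing in both arguments. Every attainable triple $(a',b',f')$ has $f'\ge\psi(a',b')$, and $f=\psi(a,b)$.

Put $m=\sqrt{b/a}$. The partial derivatives of $\psi$ at $(a,b)$ are
\[
\psi_1=2-\eps+cm<2+m,\qquad \psi_2=1-\eps+c/m<1+1/m.
\]
Choose $\alpha$ strictly between $\max(2,\psi_1)$ and $2+m$. Choose $\gamma$ strictly between $\max(1,\psi_2)$ and $1+1/m$. Then \eqref{eq:slopes} holds. For small enough $\delta$ and all $\xi\in[0,\delta]$, we also have
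\[
\psi(a-\xi,b)\ge f-\alpha\xi,\qquad\psi(a,b-\xi)\ge f-\gamma\xi.
\]

Suppose (1) fails. Apply Lemma~\ref{lem:clean} to the offending subsystems, and pass to a subsequence on which the exponents converge. This gives an attainable triple with $a'\ge a-\xi$, $b'\ge b$, and $f'<f-\alpha\xi\le\psi(a',b')$, which is impossible. The proof of (2) is the same.
\end{proof}

Write $J(\eta)=\lceil100\eta^{-1}\ln n\rceil$. If $\eta\gtrsim1$, then $J(\eta)\lesssim1$.

\begin{lemma}[Walks Escape Small Sets]\label{lem:escape}
Fix $0<\kappa\le\delta$ and $\theta>(\alpha-1)\kappa$. Let $s=\lceil\ell x^{-\kappa}\rceil$, $v\lesssim nx^{-\theta}$, and $\eta\gtrsim1$. For all large $x$, no family of sets of size at most $v$ traps the $J(\eta)$-step $s$-walk on $S$ with probability at least $\eta$.
\end{lemma}
\begin{proof}
Otherwise Lemma~\ref{lem:trap} applies along a subsequence. On a further subsequence, $N\approx\ell x^{-\xi}$ for some fixed $\xi\in[0,\kappa]$. The subsystem has $\lesssim nx^{-\theta-\xi}$ nodes, and by Lemma~\ref{lem:large}(1) it has $\gtrsim nx^{-\alpha\xi}$ nodes. Hence $\theta\le(\alpha-1)\xi\le(\alpha-1)\kappa$, a contradiction.
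\end{proof}

\subsection{Finding Many Targets}

Put $h=\lceil\log_2n\rceil$ and $t=\lfloor\ell/(2h)\rfloor$, so that $t\approx\ell$.

\begin{definition}[Targets]
A node $y$ is a \emph{$v$-target} of a path $\sigma$ if $\sigma$ has a segment of $t$ consecutive nodes, all in $\Past(y)$, whose first node $u$ satisfies $|[u,y]|\le v$.
\end{definition}

\begin{lemma}[Target Lemma]\label{lem:targets}
After passing to a subsequence, there are a constant $\theta\in[\delta/\alpha,\delta]$ and a number $v\approx nx^{-\theta}$ such that $\gtrsim p$ paths each have at least $v/4$ distinct $v$-targets.
\end{lemma}
\begin{proof}
We first find many nodes that span small intervals with a path. We then balance their number against the size of those intervals.

Set
\[
s=\lceil\ell x^{-\delta/\alpha}\rceil,\qquad J=J(1/6),\qquad v_0=nx^{-\delta},\qquad v_1=8Jsn/\ell\approx nx^{-\delta/\alpha}.
\]
The \emph{second half} of a path $\sigma$ consists of its nodes in positions greater than $\lfloor|\sigma|/2\rfloor$. Let $A_\sigma$ be the set of nodes $y$ for which some $z$ in the second half of $\sigma$ satisfies
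\[
z\preceq y\qquad\text{and}\qquad|\Past(y)\setminus\Past(z)|\le v_1.
\]

We claim that $(A_\sigma)$ traps the $J$-step $s$-walk with probability at least $1/3$. The function $|\Past(\cdot)|$ increases along every path and is at most $n$. For a fixed path and a fixed offset, its increments over all non-wrapping moves therefore sum to at most $sn$. So the expected increment in one step is at most $sn/\ell$, where a wrapping step counts as zero.

By Markov's inequality, the total increment exceeds $v_1$ with probability at most $1/8$. By \eqref{eq:wrap}, some step wraps with probability $o(1)$. Also, $X_0$ is in the second half of $\Sigma$ with probability at least $1/2$. The walk is thus trapped with probability at least $1/2-1/8-o(1)\ge1/3$, as claimed.

Call $\sigma$ \emph{good} if $|A_\sigma|\ge v_0$. If we replace the sets of the good paths by empty sets, then Lemma~\ref{lem:escape} applies, because $\delta>(\alpha-1)\delta/\alpha$. The modified family therefore traps the walk with probability less than $1/6$. It follows that $\Sigma$ is good with probability at least $1/6$, so there are $\gtrsim p$ good paths.

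Fix a good path $\sigma$. For $0\le i\le h$, let $u_i$ be its node in position $1+it$. Let $y\in A_\sigma$, with witness $z$. Then $u_h\preceq z\preceq y$. By Lemma~\ref{lem:interval},
\[
[u_0,y]\cap\Past(z)=[u_0,z]\subseteq\sigma.
\]
Since $f-\delta>a$ by Lemma~\ref{lem:three}, this gives
\[
|[u_0,y]|\le|\sigma|+v_1\lesssim nx^{-\delta/\alpha}.
\]
The numbers $|[u_i,y]|$ are nonincreasing in $i$ and lie between $1$ and $n$. So some $i=i(y)<h$ has $|[u_i,y]|\le2|[u_{i+1},y]|$. There are two cases.
\begin{itemize}
\item Every $y\in A_\sigma$ has $|[u_{i(y)},y]|\le v_0$. Then $\sigma$ has at least $v_0$ distinct $v_0$-targets. Put $v_\sigma=v_0$.
\item Some $y\in A_\sigma$ has $|[u_i,y]|>v_0$, where $i=i(y)$. Put $v_\sigma=|[u_i,y]|$. Every $y'\in[u_{i+1},y]$ satisfies $[u_i,y']\subseteq[u_i,y]$, so it is a $v_\sigma$-target for the segment starting at $u_i$. There are at least $v_\sigma/2$ such nodes $y'$.
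\end{itemize}
In both cases $\sigma$ has at least $v_\sigma/2$ distinct $v_\sigma$-targets, and $nx^{-\delta}\le v_\sigma\lesssim nx^{-\delta/\alpha}$. Round each $v_\sigma$ up to a power of two, and let $v$ be the most frequent result. Pass to a subsequence on which $\log_x(n/v)$ converges, and call the limit $\theta$.
\end{proof}

\subsection{Segments Lie Near the Boundary}

Fix $\theta$ and $v$ from Lemma~\ref{lem:targets}, and let $\Pi^*$ be the set of $\gtrsim p$ paths that it provides. For each $\sigma\in\Pi^*$, select exactly $q=\lceil v/4\rceil$ targets. For each selected target $y$, fix a segment $\tau(\sigma,y)$ that witnesses it.

Inequality \eqref{eq:slopes} is equivalent to $1-1/\gamma<1/(\alpha-1)$. So we can fix $\kappa$ with
\begin{equation}\label{eq:kappa}
\theta\left(1-\frac1\gamma\right)<\kappa<\frac{\theta}{\alpha-1}.
\end{equation}
In particular, $0<\kappa<\theta\le\delta$. Now set
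\[
s=\lceil\ell x^{-\kappa}\rceil,\qquad\eta=\frac{|\Pi^*|\,t}{4\|S\|}\gtrsim1,\qquad J=J(\eta).
\]
Call a node $z\in\Past(y)$ \emph{deep for $y$} if, with probability at least $1/2$, the $J$-step $s$-walk from $z$ never wraps and never leaves $\Past(y)$. Such a walk stays in $[z,y]$. Call the other nodes of $\Past(y)$ \emph{shallow for $y$}.

\begin{lemma}\label{lem:shallow}
For every $y$, the number of nodes shallow for $y$ is $\lesssim nx^{-\kappa}$.
\end{lemma}
\begin{proof}
The set $\Past(y)$ meets each path in a prefix. A step from a node of $\Past(y)$ can wrap or leave $\Past(y)$ only if it starts at one of the last $s$ nodes of that prefix. In the stationary walk, each step does so with probability at most $s/\ell$.

Hence the shallow nodes have total stationary probability at most $2Js/\ell\lesssim x^{-\kappa}$. By regularity, each node has stationary probability $\gtrsim1/n$.
\end{proof}

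\begin{lemma}\label{lem:boundary}
There are a node $y$ and a subsystem $T$ of $S$, with average length $\gtrsim\ell$ and average degree $\gtrsim dx^{-(\theta-\kappa)}$, such that every node $z$ of $T$ satisfies $z\preceq y$ and $|[z,y]|\le v$ in $S$.
\end{lemma}
\begin{proof}
Consider the triples $(\sigma,y,z)$ in which $\sigma\in\Pi^*$, $y$ is a selected target of $\sigma$, and $z\in\tau(\sigma,y)$. Their number is
\[
M=|\Pi^*|\,qt\gtrsim p\ell v\approx ndv.
\]
Call a triple deep or shallow according to the status of $z$ for $y$.

Suppose that at least half of the triples are deep. For each $\sigma\in\Pi^*$, pick the selected target $y$ that gives the most deep triples. Let $A_\sigma=[u,y]$, where $u$ is the first node of $\tau(\sigma,y)$. Let $A_\sigma=\emptyset$ for the other paths. All of these sets have size at most $v$.

At least $|\Pi^*|t/2$ incidences $(z,\sigma)$ form a deep triple with the target picked for $\sigma$. From each of them, the walk stays in $A_\sigma$ with probability at least $1/2$. So the walk is trapped with probability at least $\eta$. This contradicts Lemma~\ref{lem:escape}, since $\theta>(\alpha-1)\kappa$ by \eqref{eq:kappa}.

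Thus at least $M/2$ triples are shallow. Discard the pairs $(\sigma,y)$ that occur in fewer than $t/4$ shallow triples. At least $M/4$ shallow triples remain, so some node $y$ is the target in at least $M/(4n)\gtrsim dv$ of them.

Let $T$ consist of the incidences $(z,\sigma)$ of those triples, together with their nodes and paths. Every path of $T$ has length at least $t/4$. By Lemma~\ref{lem:shallow}, $T$ has $\lesssim nx^{-\kappa}$ nodes. Its average degree is therefore $\gtrsim dvx^\kappa/n\approx dx^{-(\theta-\kappa)}$. Finally, each node $z$ of $T$ lies on some segment $\tau(\sigma,y)$, so $z\preceq y$ and $|[z,y]|\le v$.
\end{proof}

\subsection{Proof Wrapup}

\begin{proof}[Proof of Theorem~\ref{thm:triple}]
Take $y$ and $T$ from Lemma~\ref{lem:boundary}. By Lemma~\ref{lem:clean}, $T$ has a regular subsystem $T'$ with minimum length $\ell'\approx\ell$ and minimum degree $\gtrsim dx^{-(\theta-\kappa)}$.

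For a path $\sigma$ of $T'$ with first node $u$, let $A_\sigma$ consist of the nodes of $T'$ in the interval $[u,y]$ of $S$. Then $|A_\sigma|\le v$. Every node of $T'$ is in $\Past(y)$, so a walk in $T'$ that starts on $\sigma$ and never wraps stays in $A_\sigma$.

Put $J'=J(1/2)$ and $s'=\lfloor\ell'/(2J')\rfloor\approx\ell$. By \eqref{eq:wrap}, the $J'$-step $s'$-walk on $T'$ is trapped with probability at least $1/2$. Apply Lemma~\ref{lem:trap} to $T'$. We get a subsystem with average length $\gtrsim\ell$, average degree $\gtrsim dx^{-(\theta-\kappa)}$, and $\lesssim v\approx nx^{-\theta}$ nodes.

By Lemma~\ref{lem:large}(2), this subsystem has $\gtrsim nx^{-\gamma(\theta-\kappa)}$ nodes. Hence $\theta\le\gamma(\theta-\kappa)$, that is, $\kappa\le\theta(1-1/\gamma)$. This contradicts \eqref{eq:kappa}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\beta$]
For $E\ge\max(1,r)$, let
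\[
g(E)=2(E-r)+(E-1)+2\sqrt{(E-r)(E-1)}.
\]
This function is strictly increasing and unbounded. Since $1/2\le r\le2$, it is at most $1$ at $E=\max(1,r)$. So $g(E)=1$ has a unique solution, and this solution is at most $2(1+r)/3$. Squaring gives
\[
5E^2-8(1+r)E+4(1+r+r^2)=0.
\]
The solution must be the smaller root, which is $E_1(r)$.

Suppose the theorem fails. Then, along a subsequence, there are acyclic bridge-free systems with at most $n$ nodes, at most $n^{r+o(1)}$ paths, and size at least $n^E$, for some fixed $E>E_1(r)$. Apply Lemma~\ref{lem:clean} with $x=n$ and pass to a further subsequence. This gives an attainable triple with $a\ge E-r>0$, $b\ge E-1>0$, and $f\le1$. But Theorem~\ref{thm:triple} gives $f\ge g(E)>1$.
\end{proof}

\section{Extremal Reductions for Preservers}

A preserver is \emph{minimal} if none of its edges can be deleted. The constructions below use only minimal preservers and hitting sets, so they run in polynomial time.

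\subsection{Reachability Preservers}

The following reduction is due to \cite{BHT23}. We include a short proof, which completes Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:rp}
$\RP(n,p)\le\beta(n,p,\infty)+2n$.
\end{lemma}
\begin{proof}
Keep an in-tree and an out-tree in each strongly connected component, at a total cost of at most $2n$ edges, and contract the components. Let $H$ be a minimal preserver in the resulting DAG. Each edge of $H$ lies on every path of $H$ for some demand pair. Assign it to one such pair.

For each demand pair, list the tails of its assigned edges in topological order. These lists form an acyclic path system of size $|E(H)|$.

Suppose this system has a bridge with nodes $v_1,\dots,v_k$ and paths $\pi_1,\dots,\pi_k$. The demand pairs of $\pi_1$ and $\pi_k$ are assigned different edges $e_1$ and $e_k$ leaving $v_1$. The lists $\pi_1,\dots,\pi_{k-1}$ give a path in $H$ from $v_1$ to $v_k$ that begins with $e_1$. Splicing it into a path for the demand pair of $\pi_k$ avoids $e_k$. This contradicts the assignment.
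\end{proof}

\subsection{Exact and Approximate Distance Preservers}

Abboud and Bodwin \cite{AB18} used layering to turn lower bounds for distance preservers into lower bounds for reachability preservers. We use the same construction to transfer upper bounds in the other direction.

\begin{lemma}[Layering]\label{lem:layer}
Suppose a directed $n$-node graph has positive integer weights, and each of $p$ demand pairs has distance at most an integer $D\ge1$. Then every minimal distance preserver $H$ has at most $\RP(2nD,pD)/D$ edges.
\end{lemma}
\begin{proof}
Build a graph on the nodes $(z,i)$ with $0\le i<2D$. For each edge $(z,y)$ of $H$ of weight $w$, include all the edges $(z,i)\to(y,i+w)$ that fit. For each demand pair $(s,t)$ and each $0\le i<D$, create a demand from $(s,i)$ to $(t,i+\dist(s,t))$. The paths for this demand correspond exactly to the shortest $s\leadsto t$ paths in $H$.

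By minimality, each edge $(z,y)$ of $H$ lies on every shortest path in $H$ for some demand pair $(s,t)$. Its $D$ copies with tails $(z,i+\dist(s,z))$, for $0\le i<D$, must then belong to every reachability preserver of the new instance. Thus $D|E(H)|\le\RP(2nD,pD)$.
\end{proof}

To control the distances, we use the standard hitting-set argument \cite{UY91}.

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
We may assume that the graph is directed, by replacing each undirected edge with two opposite edges. We may also assume that every demand pair has finite positive distance. Fix a shortest path for each demand pair, and let $L=\lceil n/\sqrt p\rceil$.

These paths have at most $n^3$ subpaths with exactly $L$ nodes. So some set $R$ of $O(n\log n/L)$ nodes meets all such subpaths. Cut each path at its nodes in $R$. Each piece is a shortest path with at most $L$ edges, and all pieces of a path except the first and last have both endpoints in $R$. The pieces therefore define at most
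\[
p'=2p+|R|^2=O(p\log^2n)
\]
new demand pairs. It suffices to preserve these, exactly or approximately.

For part (1), apply Lemma~\ref{lem:layer} with $D=L=n^{1-r/2+o(1)}$. The layered instance has $n^{2-r/2+o(1)}$ nodes and $n^{1+r/2+o(1)}$ demands. The ratio $(2+r)/(4-r)$ of these exponents lies in $[1/2,2]$. So Theorem~\ref{thm:main} bounds the exponent of the preserver size by
\[
\left(2-\frac r2\right)E_1\!\left(\frac{2+r}{4-r}\right)-\left(1-\frac r2\right)
=\frac{12-\sqrt{4+10r-5r^2}}{5}-1+\frac r2=E_2(r).
\]

For part (2), group the new demand pairs by distance into $O(\log(nW))$ ranges $[\Delta,2\Delta)$. For each range, replace every weight $w$ by the integer $\lceil wL/(\eps\Delta)\rceil$. A pair in that range with original distance $\lambda$ now has distance at most
\[
\frac{\lambda L}{\eps\Delta}+L\le\frac{2L}{\eps}+L.
\]
Any shortest path for the new weights has original weight at most $\lambda+\eps\Delta\le(1+\eps)\lambda$.

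Apply Lemma~\ref{lem:layer} with $D=\lceil2L/\eps\rceil+L$. Since $\eps$ is fixed, the calculation from part (1) gives $n^{E_2(r)+o(1)}$ edges for each range. The union over all ranges is the required preserver.
\end{proof}

\end{document}
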